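# Exact module categories over small quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the indecomposable exact module categories over Rep u_q(𝔤), for every simple Lie algebra 𝔤, under mild conditions on the odd order of q. They form finitely many orbits of G×G. The orbits are indexed by a generalized Belavin–Drinfeld triple and a Lagrangian subgroup of a finite metric group, and we compute their stabilizers. We deduce a Belavin–Drinfeld classification of all Drinfeld twists of u_q(𝔤), answering a question of Negron. We also classify the commutative exact algebras in Rep u_q(𝔤) and determine its braided autoequivalences.

## 1. Introduction

Let 𝔤 be a complex simple Lie algebra of rank r, with adjoint group G, maximal torus T, simple roots Π and root lattice Q. Short roots have (α,α)=2. Let q be a primitive l-th root of unity. We assume throughout:

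- l>1 is odd, coprime to the determinant of the Cartan matrix, and coprime to 3 in type G₂;
- l≠3; moreover l≠5 in types B, C, F, and l≠7 in type G₂.

The first line is the usual hypothesis under which u=u_q(𝔤) is factorizable. Put 𝒞=Rep u.

### Previous work

Laugwitz [La] realized 𝒞 as a relative monoidal center in order to study its module categories, and identified them with the module categories over a simpler Morita equivalent category. This leaves open the problem of classifying them. To my knowledge, the best previous results are these.

- **Module categories.** Classifications exist only in rank one: for the Taft algebra by Etingof and Ostrik [EO], and for u_q(𝔰𝔩₂) by Mombelli [M] and Nakamura, Shibata and Shimizu [NSS]. For general 𝔤, Shimizu and Yadav [SY1] show that there are infinitely many, even up to autoequivalences of 𝒞.
- **Twists.** Following Etingof and Nikshych [EN], Negron [N] constructed twists of u from Belavin–Drinfeld triples in types A, D, E. He asked whether these and their G-translates give all twists.
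- **Autoequivalences.** Davydov, Etingof and Nikshych [DEN] proved Aut^br(𝒞)≅Aut(𝔤) for l sufficiently large, and for SL_N, SO_N, Sp_N when l>N. In general a finite factor remained undetermined.

### Results

Put Q_l=Q/lQ and Λ=Q_l⊕Q_l, with the nondegenerate form

$$\langle(\lambda,\lambda'),(\mu,\mu')\rangle=(\lambda,\mu)-(\lambda',\mu').$$

A subgroup of Λ is *Lagrangian* if it is isotropic of order l^r. A *partial isometry* is a map d:S→Π, with S⊂Π, that preserves ( , ). A **datum** is a pair (d,L), where d is a partial isometry and L⊂Λ is a Lagrangian subgroup containing (α,−dα) for all α∈S.

Let P_S^± be the standard parabolic subgroups with Levi factor M_S. For p∈P_S^±, let p̄ be its image in the adjoint group of M_S. The map d induces an isomorphism θ_d between the adjoint groups of M_S and M_{dS}. Put

$$R(d)=\{(p,p')\in P_S^-\times P_{dS}^+ : \theta_d(\bar p)=\bar p'\}.$$

The group G acts on 𝒞 by braided autoequivalences [AG, DEN]. So G×G acts on the center 𝒵(𝒞)≃𝒞⊠𝒞^rev, and hence on equivalence classes of indecomposable exact 𝒞-module categories. In §5 we attach such a module category ℳ(d,L) to each datum.

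**Theorem A.** *Every indecomposable exact 𝒞-module category is a (G×G)-translate of ℳ(d,L) for a unique datum (d,L). The stabilizer of ℳ(d,L) is R(d). Thus the equivalence classes are parametrized by*

$$\bigsqcup_{(d,L)}(G\times G)/R(d).$$

*For the small quantum Borel u_q(𝔟) they are parametrized by G/B × {Lagrangian subgroups of Λ}.*

For 𝔰𝔩₂ the first set consists of one copy of PGL₂ and one copy of ℙ¹×ℙ¹ for each divisor of l. Theorem A is a root-of-unity analogue of Karolinsky's classification of Lagrangian subalgebras of 𝔤⊕𝔤, in the form given by Evens and Lu [K, EL]. With [SY1, Theorem 3], it implies that only finitely many tensor categories are Morita equivalent to 𝒞.

Call d *nilpotent* if it has no cycles, that is, if it is a Belavin–Drinfeld triple.

**Theorem B.** *The G-orbits on gauge classes of Drinfeld twists of u (equivalently, on fiber functors of 𝒞) correspond bijectively to pairs (d,s). Here d is a nilpotent partial isometry, and s is a skew-adjoint endomorphism of Q_l such that*

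$$s(\alpha-d\alpha)=\alpha+d\alpha\qquad(\alpha\in S).$$

*In types A, D, E, if l also satisfies the assumptions of [N], then every twist is gauge equivalent to a G-translate of one of Negron's twists.*

**Theorem C.** *Every indecomposable commutative exact algebra in 𝒞 is a G-translate of*

$$\operatorname{Coind}_{u_q(\mathfrak p_K^-)}^{\,u}\mathbb C[L]$$

*for a unique subset K⊂Π and a unique isotropic subgroup L⊂Q_l orthogonal to K. The stabilizer of this algebra is P_K^−.*

**Theorem D.** *Pic(𝒞)≅Aut^br(𝒞)≅Aut(𝔤).*

### Method

We classify Lagrangian algebras in 𝒵(𝒞). The main step (§3) shows that after finitely many Lusztig reflections, all highest weight vectors of such an algebra become invertible. The algebra is then determined by a few parameters (§4). These resemble the linking and root vector parameters of Andruskiewitsch and Schneider [AS]. The Borel subgroup of G×G reduces the parameters to a finite list (§§5–6). Theorem B uses a parabolic induction modelled on Delorme's classification of Manin triples [De].

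## 2. Preliminaries

Modules are finite-dimensional unless stated otherwise. A group element *fixes* an algebra if it preserves its isomorphism class.

### 2.1. Lagrangian algebras

A nonzero algebra in a finite tensor category is *simple* if it has no proper nonzero two-sided ideal. This is equivalent to being indecomposable and exact [CSZ]. For a factorizable Hopf algebra D, a *Lagrangian algebra* in Rep D is a simple commutative algebra of dimension √(dim D).

We use two theorems about an arbitrary finite tensor category 𝒜.

**(M1)** [SY1, Theorems 1–3] There is a bijection ℳ↦A_ℳ from equivalence classes of indecomposable exact 𝒜-module categories to isomorphism classes of Lagrangian algebras in 𝒵(𝒜). The algebra A_ℳ is the image of 𝟙 under the right adjoint of the functor from 𝒵(𝒜) to the dual category of ℳ. The bijection is equivariant for BrPic(𝒜)≅Aut^br(𝒵(𝒜)).

**(M2)** [OU, Theorem 5.13] Every simple commutative algebra in 𝒵(𝒜) is a subalgebra of a Lagrangian algebra.

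### 2.2. The double

We use the conventions of [J] for u. Put D=u⊗u, so that 𝒵(𝒞)=Rep D, with the reverse braiding on the second factor. We view D as a small quantum group for 𝐆=G×G. Its torus is 𝐓=T×T, its lattice is Q⊕Q with the form ⟨ , ⟩, and its simple roots are

$$\hat\Pi=\Pi_1\sqcup\Pi_2,\qquad \Pi_1=\{(\alpha,0)\},\quad \Pi_2=\{(0,-\alpha)\}.$$

For a∈Π₁, let E_a, F_a, K_a be the usual generators of the first factor. For a=(0,−α), put E_a=1⊗F_αK_α, F_a=1⊗K_α^{-1}E_α and K_a=1⊗K_α.

Modules are graded by Λ, and |x| denotes the weight of x. With q_a=q^{⟨a,a⟩/2},

$$K_ax=q^{\langle a,|x|\rangle}x,\qquad [E_a,F_b]=\delta_{ab}\frac{K_a-K_a^{-1}}{q_a-q_a^{-1}},$$

$$\Delta E_a=E_a\otimes1+K_a\otimes E_a,\qquad \Delta F_a=F_a\otimes K_a^{-1}+1\otimes F_a.$$

For Σ⊂Π̂, let u_Σ^+ and u_Σ^− be generated by the E_a and by the F_a with a∈Σ. Put

$$D_\Sigma=u_\Sigma^-\otimes\mathbb C\Lambda\otimes u_\Sigma^+,\qquad \mathcal Z_\Sigma=\operatorname{Rep}D_\Sigma,\qquad \mathfrak b^{\pm}=\mathbb C\Lambda\, u_\Sigma^\pm,\qquad \mathfrak b=\mathfrak b^+.$$

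The corresponding Levi subgroup is 𝐆_Σ, with Borel subgroup 𝐁_Σ=𝐓𝐍_Σ. A Lagrangian algebra in 𝒵_Σ has dimension l^r dim u_Σ^+. We write V^+ for the space of vectors of V killed by all E_a, a∈Σ.

The standard formula for the braiding ([J, Ch. 7], [Lu2, Ch. 32]) applies to both factors in these generators. It says that an algebra in 𝒵_Σ is commutative exactly when all weight vectors x, y satisfy

$$xy=q^{-\langle|x|,|y|\rangle}\Big(yx-\sum_{a\in\Sigma}(q_a-q_a^{-1})(F_ay)(E_ax)+\sum_{\operatorname{ht}\nu\ge2}(\Theta_\nu^-y)(\Theta_\nu^+x)\Big).\tag{1}$$

Here ν∈ℕΣ, and Θ_ν^−⊗Θ_ν^+∈u_Σ^−⊗u_Σ^+ is the component of degree (−ν,ν) of the quasi-R-matrix, with a summation suppressed.

The excluded values of l enter through the following lemma.

**Lemma 2.1.** *We have ⟨a,a⟩≢0 mod l for a∈Π̂, and ⟨a−b,a−b⟩≢0 mod l for distinct a, b in the same Π_i. If L⊂Λ is isotropic, then the pairs (α,β)∈Π×Π with (α,−β)∈L form the graph of a partial isometry d_L.*

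*Proof.* For distinct simple roots, (α−β,α−β)/2 lies in {2,3} in types A, D, E. It lies in {2,…,6} in types B, C, F, and equals 7 in type G₂. Also (α,α)∈{2,4,6}. This gives the first sentence.

So two distinct pairs in L share no entry. For two pairs (α,β) and (α′,β′), isotropy gives (α,α′)≡(β,β′) mod l. Both numbers lie in {2,4,6}, or both lie in {0,−1,−2,−3}. Hence they are equal. ∎

### 2.3. Parabolic subalgebras

Let Σ′⊂Σ. Let 𝔭^± be the Hopf subalgebra generated by 𝔟^± and D_{Σ′}, and let 𝐏^±=𝐆_{Σ′}𝐔^± be the corresponding subgroup of 𝐆_Σ. We inflate D_{Σ′}-modules along the Hopf projections π:𝔭^±→D_{Σ′}, and put Coind^±=Hom_{𝔭^±}(D_Σ,−).

Let 𝔲={x∈𝔭^+ : (id⊗π)Δx=x⊗1}. Then 𝔭^+=𝔲#D_{Σ′} and u_Σ^+=𝔲#u_{Σ′}^+. For a 𝔭^+-module V, the invariants V^𝔲 form its largest inflated submodule.

Both 𝔞=𝔲 and 𝔞=u_Σ^+ are local Frobenius algebras. Embedding a module in its injective hull gives

$$\dim V\le\dim\mathfrak a\cdot\dim V^{\mathfrak a},\quad\text{with equality if and only if }V\text{ is }\mathfrak a\text{-free}.\tag{2}$$

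A 𝔭^+-module V is projective if and only if it is 𝔲-free and V^𝔲 is D_{Σ′}-projective. For the "if" direction, use the Hochschild–Serre spectral sequence and the fact that simple 𝔭^+-modules are inflated. For the converse, 𝔭^+ is free over 𝔲, and taking 𝔲-invariants preserves injectives.

### 2.4. The group action

We recall the action defined by the quantum Frobenius map [Lu1, DL, AG]; see [AnG] for parabolic and Levi subgroups.

Let H be one of the groups 𝐆_Σ or 𝐏^±. Let u(H) be its small quantum group, U(H) its divided power quantum group, and O_q(H) its quantum function algebra. Then O(H) is a central Hopf subalgebra of O_q(H), and the fiber of O_q(H) at 1 is u(H)^*.

A *lift* of h∈H is a unit γ∈O_q(H)^* such that γ(fφ)=f(h)γ(φ) for f∈O(H) and φ∈O_q(H). It normalizes u(H), and

$$\Phi_\gamma=\Delta(\gamma^{-1})(\gamma\otimes\gamma)\in u(H)\otimes u(H).$$

For a u(H)-module algebra A with multiplication μ, the translate hA is the space A with x acting as γ^{-1}xγ, and with multiplication μ∘Φ_γ. Two lifts differ by a unit of u(H), so hA is well defined up to isomorphism. The action has the following properties.

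**(G1)** It commutes with restriction and inflation, and hence with their right adjoints Coind^± and (−)^𝔲. In particular, 𝐔^± fixes inflated algebras.

**(G2)** If A is a U(H)-module or module algebra, then γ:hA→A is an isomorphism.

**(G3)** An element t∈𝐓 is lifted by any t̃∈𝐓 with t̃^l=t. In either factor, the root subgroup elements x_α(c) and x_{−α}(c) are lifted by ∑c^nE_α^{(ln)} and ∑c^nF_α^{(ln)}.

**(G4)** Lusztig's operator γ=T″_{α,1} lifts a representative of the simple reflection. By [Lu2, 5.3.4 and 37.1], Φ_γ=1+∑_{n>0}c_nF_α^n⊗E_α^n, and γ exchanges E_α and F_α up to invertible Cartan elements.

For a∈Π̂, call this representative ṡ_a. Then γ^{-1}E_aγ has the same kernel as F_a, and Φ_γ is the identity on ker F_a⊗ker F_a.

### 2.5. Functions on the unipotent group

Write Σ_i=Σ∩Π_i and 𝐍_Σ=N₁×N₂. The infinite-dimensional quantum function algebra 𝒩_i=O_q(N_i) is a U(𝐁_Σ)-module algebra. We use these facts from [DK, DL].

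- 𝒩_i is generated by elements Y_a (a∈Σ_i) of weight −a, with E_bY_a=δ_{ab}. Its defining relations are the quantum Serre relations.
- 𝒩_i contains O(N_i) as a central subalgebra, on which U(𝐁_Σ) acts through the Frobenius map. So 𝔟 acts trivially on it, and N_i acts by right translation. The element Y_a^l is, up to a scalar, the coordinate function of the simple root a.
- The fiber 𝒩̄_i of 𝒩_i at 1∈N_i is the dual of u_{Σ_i}^+. In particular 𝒩̄_i^+=ℂ.

## 3. Every Lagrangian algebra has a generic translate

Fix Σ. Call a nonzero 𝔟-module algebra A **generic** if every nonzero weight vector of A^+ is invertible.

We say that A *contains y_a* if it has an element y_a of weight −a with E_by_a=δ_{ab} for all b∈Σ. A *maximal 𝔟-ideal* is one that is maximal among proper 𝔟-stable two-sided ideals.

**Lemma 3.1.** *Let A be a commutative algebra in 𝒵_Σ, let I be a proper 𝔟-stable two-sided ideal, and put Ā=A/I.*

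*(a) For weight vectors e∈Ā^+ and x∈Ā, we have ex=q^{−⟨|e|,|x|⟩}xe. The ideal I is a maximal 𝔟-ideal if and only if Ā is generic. In that case Ā^+≅ℂ[L] for an isotropic subgroup L=L(Ā)⊂Λ, and y_a is unique if it exists.*

*(b) If Ā contains y_a, then I is F_a-stable, and in Ā*

$$y_ax=q^{\langle a,|x|\rangle}\big(xy_a-(q_a-q_a^{-1})F_ax\big).\tag{3}$$

*(c) If Ā is generic, I is F_a-stable and ⟨a,L⟩≠0, then Ā contains y_a.*

*Proof.* (a) Apply (1) with a lift of e as the left factor. All terms but the first lie in I, which gives the commutation rule. So Āe is a 𝔟-stable two-sided ideal. If I is maximal, every nonzero such e is therefore invertible. Conversely, every nonzero 𝔟-stable ideal of Ā contains a nonzero weight vector of Ā^+.

If Ā is generic, then Ā^+ is a finite-dimensional graded division algebra. It is thus a twisted group algebra of a subgroup L. Taking x=e gives ⟨λ,λ⟩=0 on L, so L is isotropic because l is odd. Then Ā^+ is commutative, and hence isomorphic to ℂ[L]. Finally, y_a is unique because a∉L.

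(b) Apply (1) with a lift of y_a as the left factor. Modulo I, only the terms displayed in (3) survive. Taking x∈I gives F_ax∈I.

(c) Choose a nonzero e∈Ā^+ of weight λ with ⟨a,λ⟩≠0. Then E_bF_ae=δ_{ab}ce with c≠0. Take y_a=c^{-1}(F_ae)e^{-1}. ∎

**Lemma 3.2 (reflection).** *Let A be a commutative algebra in 𝒵_Σ, and let I be a maximal 𝔟-ideal that is not F_a-stable. Then ṡ_aA has a maximal 𝔟-ideal I′ with*

$$\dim I'<\dim I\qquad\text{and}\qquad |L(\dot s_aA/I')|\le|L(A/I)|.$$

*Proof.* Take Σ′={a}, so that 𝔭^+=𝔟·ℂ[F_a]. Let I′={x : 𝔭^+x⊂I} be the largest 𝔭^+-submodule of I. It is a two-sided ideal, because 𝔭^+ is a Hopf subalgebra. By hypothesis I′≠I.

Put A′=A/I′ and Ā=A/I. Since ṡ_a∈𝐏^+, the space I′ is also a 𝔭^+-stable ideal of ṡ_aA, with quotient ṡ_aA′. By (G1) and (G4), the algebra (ṡ_aA′)^+ is the subalgebra

$$C=\{x\in (A')^{\mathfrak u}: F_ax=0\}$$

of A′, with its original multiplication and with weights reflected by s_a. We show that the projection A′→Ā embeds C in Ā^+.

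Suppose x∈C lies in I/I′. Then 𝔭^+x=𝔟x⊂I/I′. But I/I′ contains no nonzero 𝔭^+-submodule, so x=0. Thus C embeds in Ā^𝔲.

The E_b with b≠a act by zero on Ā^𝔲. Suppose that Ā^𝔲≠Ā^+. Since E_a is nilpotent, there is a weight vector x∈Ā^𝔲 with 0≠E_ax∈Ā^+. Then x(E_ax)^{-1} is an element y_a. By Lemma 3.1(b), I is F_a-stable, a contradiction. So Ā^𝔲=Ā^+.

Hence C is a graded subalgebra of ℂ[L(Ā)], and so is the group algebra of a subgroup. Thus ṡ_aA′ is generic, and Lemma 3.1(a) finishes the proof. ∎

**Theorem 3.3.** *Let A be a Lagrangian algebra in 𝒵_Σ. Then gA is generic for some g∈𝐆_Σ. Moreover, L(A/I) is Lagrangian for every maximal 𝔟-ideal I of A.*

*Proof.* Start with any maximal 𝔟-ideal I and apply Lemma 3.2 as long as possible. The dimension of the ideal drops at each step. So we reach a translate gA and a maximal 𝔟-ideal that is stable under every F_a. Since gA is simple, this ideal is zero, and gA is generic.

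By (2), |L(gA)|≥l^r. The order of the group never increased along the way, so |L(A/I)|≥l^r. As L(A/I) is isotropic, it is Lagrangian. ∎

## 4. Generic algebras

For a Lagrangian subgroup L, let S_L be the set of α in the domain of d_L such that (α,0) and (0,−d_Lα) both lie in Σ. The characters χ_α=(α,−d_Lα) of 𝐓, for α∈S_L, are part of a basis of Q⊕Q.

**Proposition 4.1.** *Let A be a generic commutative algebra in 𝒵_Σ such that L=L(A) is Lagrangian. There are invariants n(A)∈𝐍_Σ and κ_α(A)∈ℂ, for α∈S_L, with the following properties.*

*(a) Every 𝐁_Σ-translate of A is generic with the same group L. For g∈𝐍_Σ and t∈𝐓,*

$$n(gA)=n(A)g^{-1},\qquad n(tA)=t\,n(A)\,t^{-1},\qquad \kappa_\alpha(tA)=\chi_\alpha(t)\,\kappa_\alpha(A).$$

*(b) A is a Lagrangian algebra, and it is free over u_Σ^+.*

*(c) If n(A)=1, then A is determined up to isomorphism by L and the numbers κ_α(A).*

*Proof.* For a∈Σ we have a∉L=L^⊥. So A contains every y_a, by Lemma 3.1(c).

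*The invariants.* For a≠b put c=2⟨a,b⟩/⟨a,a⟩, and let σ_{ab}∈A be the quantum Serre expression of degree 1−c in y_a and degree 1 in y_b. The twisted Leibniz rule implies that σ_{ab}∈A^+; this is the computation in [Lu2, §1.4].

The weight of σ_{ab} is −ν, where ν=(1−c)a+b, and

$$\langle\nu,\nu\rangle=(1-c)\langle a,a\rangle+\langle b,b\rangle=\langle a-b,a-b\rangle.$$

If a and b lie in the same Σ_i, then ν∉L by Lemma 2.1, and so σ_{ab}=0.

Therefore Y_a↦y_a defines a map φ_i:𝒩_i→A of 𝔟-module algebras. It is the only such map, because the y_a are unique. It sends O(N_i) to the weight zero part of A^+, which is ℂ. So it restricts to evaluation at a point n_i∈N_i. Put n(A)=(n₁,n₂).

If a∈Σ₁ and b∈Σ₂, then y_ay_b−y_by_a lies in A^+ and has weight −a−b. It vanishes unless a+b=χ_α for some α∈S_L. In that case call it z_α, and put κ_α(A)=z_α^l∈ℂ. Note that κ_α(A)=0 if and only if z_α=0.

(a) The first assertion follows from (G1) with Σ′=∅. Let γ lift an element b∈𝐁_Σ. By (G2) and uniqueness, the map φ_i for bA is φ_i∘γ^{-1}. This gives both formulas for n. A lift t̃ of t replaces y_a by a(t̃)y_a. So it multiplies z_α by χ_α(t̃), and κ_α by χ_α(t).

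(b) By (a), we may assume n(A)=1 when computing dim A. Multiplication then gives a 𝔟-linear map

$$\bar{\mathcal N}_1\otimes\bar{\mathcal N}_2\otimes A^+\longrightarrow A.\tag{4}$$

The u_Σ^+-socle of the source is 1⊗1⊗A^+, so the map is injective. By (2) it is bijective. Thus dim A=l^r dim u_Σ^+, and A is free by (2). It is simple by Lemma 3.1(a).

(c) Let A and A′ have n=1 and the same L and κ. Choose a graded algebra isomorphism A^+→A′^+. It sends each z_α to z′_α times an l-th root of unity. The χ_α are part of a basis of Λ, so after rescaling by a character of L it sends z_α to z′_α.

Extend this isomorphism by (4) to a 𝔟-linear bijection A→A′. It is multiplicative, because products in both algebras are brought to the form (4) by the same rules. These are the relations of the 𝒩̄_i, the commutators z_α, and the rule of Lemma 3.1(a). It commutes with the F_a by (3). ∎

## 5. The standard algebras

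Let (d,L) be a datum, and put Σ(d)={(α,0),(0,−dα) : α∈S}. Then 𝐆_{Σ(d)}=M_S×M_{dS}. Define

$$\bar R(d)=R(d)\cap\mathbf G_{\Sigma(d)},\qquad \mathbf T_d=\{t\in\mathbf T:\chi_\alpha(t)=1\text{ for all }\alpha\in S\}.$$

The group R̄(d) is generated by the torus 𝐓_d and the elements (x_{±α}(c),x_{±dα}(c)) with α∈S.

### The core

Let ℋ be the category of L-graded spaces with operators E_α, F_α (α∈S) of degrees ±(α,−dα) that satisfy the relations of the small quantum group of S. Here K_α acts in degree (λ,λ′) by q^{(α,λ)}=q^{−(dα,λ′)}.

This is a relative center in the sense of [La], over the category of L-graded spaces. We have ℋ=Rep H, where H=u_S^−⊗ℂ^L⊗u_S^+ is a braided Drinfeld double. It is braided by the usual formula, using the form (λ,μ) on L. Since L is isotropic, this form equals (λ′,μ′).

There are therefore two braided functors:

- Ψ₁:ℋ→Rep u(M_S) gives weight λ to a vector of degree (λ,λ′);
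- Ψ₂:ℋ→Rep u(M_{dS}) gives it weight −λ′, and lets E_{dα}, F_{dα} act as E_α, F_α.

The functor ⊗:ℋ⊠ℋ^rev→ℋ is central. So its right adjoint sends 𝟙 to a commutative algebra [SY2, Corollary 6.7], called the canonical algebra. As a module this is H^* with the two regular actions. It contains X⊠X^* for every simple object X. It is fixed by φ⊠φ for every braided autoequivalence φ of ℋ.

The **core** C(d,L)∈𝒵_{Σ(d)} is the image of the canonical algebra under Ψ₁⊠Ψ₂. For Σ⊃Σ(d), take Σ′=Σ(d) in §2.3 and put

$$A_\Sigma(d,L)=\operatorname{Coind}^-C(d,L),\qquad R_\Sigma(d)=\bar R(d)\,\mathbf U^-.$$

**Lemma 5.1.** *A_Σ(d,L) is a generic Lagrangian algebra with group L, and it is fixed by R_Σ(d).*

*Proof.* We first treat the core, which has dimension l^r dim u_{Σ(d)}^+. Its highest weight vectors are the functionals on H that vanish on all HE_α and F_αH. They have a basis e_x, for x∈L, given by

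$$e_x(fhe)=\varepsilon(f)\,h(x)\,\varepsilon(e)\qquad(f\in u_S^-,\ h\in\mathbb C^L,\ e\in u_S^+).$$

The vector e_x has weight x. The value (e_xe_y)(1) is obtained by pairing e_x and e_y with the two legs of the R-matrix. Only the Cartan part contributes, so this value is a power of q. Hence e_xe_{−x} is a nonzero scalar, and the core is generic with group L.

Next we show that R̄(d) fixes the core. Let γ be the lift (G3) of x_{±α}(c), with α∈S. Conjugation by γ on the generators indexed by S, and the twist Φ_γ, are computed inside the divided power algebra of S. So they are given by formulas that depend only on the Gram matrix of S, and they preserve degrees modulo l.

These formulas define a braided autoequivalence φ of ℋ such that Ψ₁φ≅x_{±α}(c)Ψ₁ and Ψ₂φ≅x_{±dα}(c)Ψ₂. For t∈𝐓_d, choose a lift t̃∈𝐓_d. It rescales E_α and E_{dα} by the same scalar, so it too comes from an autoequivalence φ of ℋ. In each case φ⊠φ fixes the canonical algebra. So R̄(d) fixes the core.

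Now let A=A_Σ(d,L). It is fixed by R_Σ(d), by (G1). Let ev:A→C(d,L) be evaluation at 1, a map of 𝔭^−-module algebras. By adjunction, it suffices to check (1) after applying ev. The terms with ν∉ℕΣ(d) then vanish, because Θ_ν^− acts by zero on the core. The remaining terms give (1) for the core. So A is commutative.

Since D_Σ=𝔭^−u_Σ^+, the map ev embeds A^+ in ℂ[L]. Hence A is generic. As dim A=l^r dim u_Σ^+, inequality (2) forces L(A)=L. Proposition 4.1(b) completes the proof. ∎

We define **ℳ(d,L)** as the module category corresponding to A_Π̂(d,L) under (M1). Note that R_Π̂(d)=R(d).

**Lemma 5.2.** *Let A be any generic commutative algebra with group L that is fixed by R_Σ(d). Then n(A)=1, and κ_α(A)≠0 exactly when α∈S. Consequently A is a 𝐓-translate of A_Σ(d,L).*

*Proof.* The torus 𝐓_d contains the image of the cocharacter (ρ^∨,ρ^∨), whose only fixed point in 𝐍_Σ is 1. So n(A)=1. If α∉S, then χ_α is nontrivial on 𝐓_d, so κ_α(A)=0.

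Suppose κ_α(A)=0 for some α∈S. Choose t∈𝐓 with χ_α(t)≠1 and χ_β(t)=1 for all β≠α. By Proposition 4.1, t fixes A. So the stabilizer of A contains the subgroup {(x_α(c),x_{dα}(c))} and its conjugate by t. It therefore contains an element (x_α(c),1) with c≠0. This contradicts n(gA)=n(A)g^{-1}.

The last assertion follows from Proposition 4.1, since 𝐓 rescales the κ_α independently. ∎

## 6. Proofs of Theorems A and D

**Theorem 6.1.** *Every Lagrangian algebra in 𝒵_Σ is a 𝐆_Σ-translate of A_Σ(d,L), for a unique datum with Σ(d)⊂Σ. The stabilizer of A_Σ(d,L) is R_Σ(d). The generic algebras in its orbit are exactly its 𝐁_Σ-translates.*

*Proof.* By Theorem 3.3, a Lagrangian algebra has a generic translate A, and L=L(A) is Lagrangian. Translating by 𝐍_Σ, we may assume n(A)=1. Let d be the restriction of d_L to {α : κ_α(A)≠0}. By Proposition 4.1 and Lemma 5.2, A is a 𝐓-translate of A_Σ(d,L). In particular, every generic Lagrangian algebra is a 𝐁_Σ-translate of a standard one.

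For uniqueness, note that 𝐁_ΣR_Σ(d) is open and dense in 𝐆_Σ. Indeed, it equals 𝐔^+·𝐁_{Σ(d)}R̄(d)·𝐔^−. The middle factor is the preimage of the big Bruhat cell under the map (m,m′)↦θ_d(m̄)m̄′^{-1}.

Let A=A_Σ(d,L) and A′=A_Σ(d′,L′), and suppose gA≅A′. Two dense open sets meet, so

$$b'p'g=bp\qquad\text{for some }b,b'\in\mathbf B_\Sigma,\ p\in R_\Sigma(d),\ p'\in R_\Sigma(d').$$

Then b′^{-1}b carries A to A′. Write b′^{-1}b=g₀t with g₀∈𝐍_Σ and t∈𝐓. Comparing the invariants n gives g₀=1. Comparing L and κ then gives (d,L)=(d′,L′) and t∈𝐓_d. Thus g=p′^{-1}tp∈R_Σ(d). ∎

**Proof of Theorem A.** Apply (M1) and Theorem 6.1 with Σ=Π̂.

The center of Rep u_q(𝔟) is 𝒵_{Π₁}, by the standard decomposition of the double of u_q(𝔟) into u and a copy of the Cartan part. Depending on conventions, the braiding may be reversed, which does not affect commutativity. For Σ=Π₁ the map d must be empty, and 𝐆_Σ/R_Σ(d) is the flag variety. ∎

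Put L₀={(λ,−λ)}. By construction, A₀=A_Π̂(id,L₀) is the canonical algebra of 𝒞. It corresponds to the regular module category, and its stabilizer is the diagonal G_Δ.

**Proof of Theorem D.** We have Pic(𝒞)≅Aut^br(𝒞) by [DN] and [SY1]. Under this isomorphism the map φ↦(φ⊠id)A₀ becomes, up to inversion, the map ℳ↦A_ℳ on invertible module categories. So it is injective, by (M1).

The largest subobject of (φ⊠id)A₀ lying in 𝒞⊠𝟙 is 𝟙, because Hom(X⊠𝟙,A₀)=Hom(X,𝟙). On the other hand, A_Π̂(d,L) contains the object (Coind_{u_q(𝔭_S^−)}^u 𝟙)⊠𝟙. So the datum of (φ⊠id)A₀ has S=Π.

Then d is a diagram automorphism, L={(λ,−dλ)}, and A_Π̂(d,L)=(id⊠d)A₀. Since every ψ⊠ψ fixes A₀, there are g,g′∈G with

$$(\varphi\boxtimes\mathrm{id})A_0\cong(g\boxtimes g'd)A_0\cong(g\,d^{-1}g'^{-1}\boxtimes\mathrm{id})A_0.$$

Hence φ comes from Aut(𝔤). Distinct elements of Aut(𝔤) give non-isomorphic algebras, by Theorem 6.1. ∎

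## 7. Proof of Theorem C

View 𝒞 inside 𝒵_{Π₁}, and write A(K,L) for the coinduced algebra in the theorem. As in Lemma 5.1, it is commutative and generic, and hence simple.

Let A be a simple commutative algebra in 𝒞. By (M2) and Theorem 6.1, after a translation it is a subalgebra of some

$$\tilde A=A_{\Pi_1}(\emptyset,\tilde L)=\bar{\mathcal N}_1\otimes\mathbb C[\tilde L].$$

Then A^+=ℂ[L] for a subgroup L⊂L̃. Put K={α : y_α∉A}. By Lemma 3.1(c), L is orthogonal to K. Define 𝔲 using Σ′=K.

*Upper bound.* Suppose that A^𝔲≠A^+. Choose a weight vector x∈A^𝔲∖A^+ with E_βx∈A^+ for all β. We have E_βx=0 for β∉K. Since β−β′∉L for β≠β′, exactly one E_βx is nonzero. Then y_β=x(E_βx)^{-1} lies in A with β∈K, a contradiction. So A^𝔲=A^+, and (2) gives dim A≤|L| dim 𝔲.

*Lower bound.* Let 𝒦⊂A be the subalgebra generated by the elements F_{β₁}⋯F_{β_k}y_α, with α∉K, β_i∈K and k≥0. By (3), 𝒦⊂𝒩̄₁, and y_β𝒦⊂𝒦y_β+𝒦 for β∈K. Hence 𝒩̄₁=𝒦·⟨y_β : β∈K⟩. The second factor has dimension dim u_K^+, so dim 𝒦≥dim 𝔲.

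Thus A=𝒦⊗ℂ[L]. It has dimension |L| dim 𝔲 and is determined inside Ã by (K,L).

Now A(K,L) is also a subalgebra of Ã of this dimension, and its 𝔲-invariants are ℂ[L]. So it contains no y_β with β∈K. By the dimension formula just proved, it contains all the other y_α. Therefore A=A(K,L).

*Stabilizers.* The lifts (G3) preserve weights. Also ℂ[L] is the only simple commutative algebra that is the sum of the characters λ∈L of u(M_K). So M_K fixes ℂ[L], and P_K^− fixes A by (G1). The stabilizer is therefore a parabolic subgroup P_{K′}^− with K′⊃K.

Let α∉K. Then y_α^l=0 in A. By Proposition 4.1(a), y_α^l≠0 in x_α(1)A⊂x_α(1)Ã. An isomorphism must preserve y_α, so x_α(1) does not fix A. Hence K′=K.

The subgroups P_K^− are pairwise non-conjugate and self-normalizing. So the orbit determines K, and then L. ∎

## 8. Proof of Theorem B

Call two algebras A, A′ in 𝒵_Σ **transverse** if A⊗A′ is projective and dim Hom(𝟙,A⊗A′)=1. This relation is symmetric and invariant under simultaneous translation.

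For two module algebras over any finite-dimensional Hopf algebra, A⊗A′ is projective as soon as its unit 𝟙→A⊗A′ factors through a projective module. Indeed, the identity of A⊗A′ factors as

$$A\otimes\mathbb 1\otimes A'\to A\otimes(A\otimes A')\otimes A'\to A\otimes A'.$$

**Lemma 8.1.** *An indecomposable exact 𝒞-module category ℳ is equivalent to Vec if and only if A_ℳ is transverse to A₀.*

*Proof.* Let B be the image of A_ℳ in 𝒞. By [Sh], B is the end of the internal endomorphism algebras of the objects of ℳ, and Hom(𝟙,B)=End(id_ℳ).

If ℳ=Vec, then B represents an exact functor, so it is injective and hence projective. Also Hom(𝟙,B)=ℂ.

Conversely, suppose B is projective. Each internal Hom object Y of ℳ is a B-module. So it is a summand of B⊗Y and is projective. The exact internal Hom functors therefore send short exact sequences to split ones, and ℳ is semisimple. If also Hom(𝟙,B)=ℂ, then ℳ=Vec.

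Let Ind be the right adjoint of the forgetful functor 𝒵(𝒞)→𝒞. Then A_ℳ⊗A₀≅Ind B, and Hom(𝟙,Ind B)=Hom(𝟙,B). If B is projective, so is Ind B. If Ind B is projective, then the unit of B factors through a projective object, via the counit of the adjunction. So B is projective. ∎

**Lemma 8.2.** *Let Σ′⊂Σ, and let A∈𝒵_Σ and A′∈𝒵_{Σ′} be nonzero algebras. Then A is transverse to Coind^+A′ if and only if A is 𝔲-free and A^𝔲 is transverse to A′.*

*Proof.* We have A⊗Coind^+A′≅Coind^+(A⊗A′). As in the preceding proof, this is projective if and only if A⊗A′ is 𝔭^+-projective, and the two modules have the same invariants.

As a 𝔲-module, A⊗A′ is a sum of copies of A, and its 𝔲-invariants are A^𝔲⊗A′. Now apply the criterion of §2.3. ∎

**Lemma 8.3.** *Let A be Lagrangian in 𝒵_Σ, and suppose that mA is 𝔲-free for all m∈𝐆_{Σ′}. Then some such mA is generic. In particular, a Lagrangian algebra that is free over u_Σ^+ is generic.*

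*Proof.* Apply Lemma 3.2 repeatedly, using only roots in Σ′. We obtain m∈𝐆_{Σ′} and a maximal 𝔟-ideal I of mA that is 𝔭^+-stable. Put Ā=mA/I.

The module mA⊗Ā is 𝔲-free, because Ā has a filtration with inflated subquotients. So its summand Ā is 𝔲-free.

By (1), Ā^𝔲 is a commutative algebra in 𝒵_{Σ′}. It is generic, and its group is Lagrangian by Theorem 3.3. So it has dimension l^r dim u_{Σ′}^+, by Proposition 4.1.

By (2), Ā is then free over u_Σ^+, and hence injective. It therefore contains every y_a. By Lemma 3.1(b), I is D_Σ-stable, so I=0. The last assertion is the case Σ′=∅. ∎

Put A_Σ^−(d,L)=Coind^+C(d,L).

The flip of the two factors of D reverses the braiding and exchanges positive and negative parabolic subalgebras. The flip of C(d,L) is generic, by the computation in Lemma 5.1 with the opposite triangular decomposition. By Lemma 5.2, it is a 𝐓-translate of the core of (d^{-1}, flip L). So the flip exchanges the families A_Σ and A_Σ^− up to 𝐓-translation.

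**Proposition 8.4.** *Let 𝒪 and 𝒪′ be the 𝐆_Σ-orbits of A=A_Σ(d,L) and A′=A_Σ^−(d′,L′). Then 𝒪×𝒪′ contains a transverse pair if and only if L∩L′=0. In that case the transverse pairs form a single 𝐆_Σ-orbit, which contains (tA,A′) for some t∈𝐓.*

*Proof.* We use induction on |Σ|. If Σ=∅, the algebras are ℂ[L] and ℂ[L′], and the claim is clear.

*Case 1: Σ(d)=Σ(d′)=Σ≠∅.* Let 2ρ_S be the sum of the positive roots of M_S. The weight x=(2ρ_S,−2ρ_{dS}) depends only on Σ, and it is a nonzero element of L∩L′.

The simple module V of highest weight x is nontrivial and self-dual. It is contained in both cores, as the image of X⊠X^* for the simple object X of highest weight x. Since x is a restricted weight, V extends to the divided power algebra. So 𝐆_Σ fixes V, by (G2).

Thus every algebra in 𝒪 or 𝒪′ contains 𝟙⊕V, and no pair is transverse.

*Case 2: otherwise.* Using the flip, we may assume that Σ′=Σ(d′) is smaller than Σ. Put C′=C(d′,L′).

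Suppose (A₁,A′) is transverse, with A₁∈𝒪. For m∈𝐆_{Σ′}, the algebra mA₁ is transverse to Coind^+(mC′), so it is 𝔲-free. By Lemma 8.3 and Theorem 6.1, A₁ is a 𝐏^+-translate of A. Hence every transverse pair is conjugate to one of the form

$$(A,\ \operatorname{Coind}^+(mC')),\qquad m\in\mathbf G_{\Sigma'}.$$

Since A is 𝔲-free, such a pair is transverse if and only if (A^𝔲,mC′) is.

The algebra A^𝔲 is generic in 𝒵_{Σ′}, with group L and n=1. Its invariants κ_α are among those of A. So it is a 𝐓-translate of A_{Σ′}(d₁,L), where d₁ is the restriction of d to the pairs of roots lying in Σ′. The induction hypothesis now gives the existence criterion and the representative.

For uniqueness, suppose that m₁ and m₂ both give transverse pairs. By induction, some h∈𝐆_{Σ′} fixes A^𝔲 and carries m₁C′ to m₂C′. Then (hA)^𝔲≅A^𝔲, so hA is generic. By Theorem 6.1,

$$hA\cong vbA\qquad\text{for some }v\in\mathbf U^+,\ b\in\mathbf B_{\Sigma'}.$$

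The element b fixes A^𝔲, so b∈𝐓_{d₁} by Proposition 4.1.

Let Z be the center of 𝐆_{Σ′}. The pairs of roots of d are disjoint, and each pair not belonging to d₁ has a root outside Σ′. Elements of Z take arbitrary values on the simple roots outside Σ′. Hence 𝐓_{d₁}=Z𝐓_d, and hA≅vzA for some z∈Z.

Both v and z fix every algebra Coind^+(mC′). So (vz)^{-1}h fixes A and carries Coind^+(m₁C′) to Coind^+(m₂C′). ∎

**Proof of the first part of Theorem B.** Gauge classes of twists correspond to fiber functors, that is, to module categories equivalent to Vec. The action of G on them is the action of G_Δ.

Apply Lemma 8.1 and Proposition 8.4 with A′=A₀. The orbit of ℳ(d,L) contains a fiber functor if and only if L∩L₀=0. In that case its fiber functors form one G_Δ-orbit.

The Lagrangian subgroups with L∩L₀=0 are

$$L_s=\{(\lambda+s\lambda,\ \lambda-s\lambda):\lambda\in Q_l\},\qquad s\text{ skew-adjoint}.$$

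The condition (α,−dα)∈L_s reads s(α−dα)=α+dα. It forces d to be nilpotent, since the sum over a cycle would be a nonzero element of L_s∩L₀.

For nilpotent d, the vectors α−dα are linearly independent. So 𝐓=T_Δ𝐓_d, and ℳ(d,L_s) is itself a fiber functor. ∎

**Proof of the second part.** Negron constructs a twist J=J_{d,s} for every pair (d,s); his equation (EQ–S) is our equation for s. We use two of its properties. The first is read off from his formula, and the second follows from [N, Theorem II].

1. J is the sum of a Cartan twist J₀ and terms whose degrees in Q are nonempty sums of the vectors dα−α. Moreover J₀(λ,μ)/J₀(μ,λ)=q^{±(sλ,μ)}.
2. The algebra (u^J)^* has exactly l^{r−|S|} one-dimensional representations.

Let A_J be the Lagrangian algebra of J. As a D-module, it is coinduced from the trivial module of the subalgebra (u^J)^*⊂D(u^J)≅D. This embedding is built from the R-matrix J₂₁^{-1}RJ. So the module A_J varies continuously with J.

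For J₀, the subalgebra lies in 𝔟^−, after flipping the factors if necessary. The characters (λ,λ′) of 𝔟^− that are trivial on it are those with λ−λ′=±s(λ+λ′). Thus A_{J₀} is coinduced from the 𝔟^−-module ℂ[L_{±s}]. It is free over u_Π̂^+, with highest weights L_{±s}. The flip and the sign depend only on conventions, and not on (d,s).

A cocharacter of T that is positive on all dα−α contracts J to J₀. Freeness is an open condition, and the highest weights are locally constant in a family of free modules. Both are unchanged by T-translation. By Lemma 8.3, A_J is therefore generic, with group L_{±s}.

The twist J is invariant under the torus {t∈T : α(t)=(dα)(t) for all α∈S}, which contains the image of ρ^∨. So n(A_J)=1. The invariants κ of A_J also vanish outside the pairs of d, because the vectors α−d_{L_s}α are linearly independent.

Let S′⊂S index the pairs where κ is nonzero. We show that S′=S, by induction on |S|. If S′≠S, then by induction and Proposition 4.1, J_{d,s} is gauge equivalent to a T-translate of J_{d|S′,s}. The two twisted Hopf algebras are then isomorphic, which contradicts property 2.

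So J_{d,s} lies in the orbit labelled (d,s), or uniformly in the orbit labelled (d^{-1},−s). In either case, Negron's twists meet every G-orbit. ∎
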